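\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\setpart}{\mathfrak{P}}
\newcommand{\pos}{\mathscr{P}}
\newcommand{\vn}{\mathscr{M}}
\newcommand{\types}{\mathscr{B}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\title{A Thoma theorem for the infinite trisymmetric group\\
and for the products of infinite symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
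\maketitle

\begin{abstract}
We classify the spherical functions of $(\sym_\infty)^k$ with respect to the diagonal subgroup, for every $k$. The case $k=2$ is Thoma's theorem, and the case $k=3$ is that of Neretin's trisymmetric group. The classification also covers the pairs whose subgroup is a product of wreath products. The parameter is an even unit vector in the free supercommutative algebra on a species of graded Hilbert spaces, and it is unique up to isomorphism. The proof splits a representation into ``molecules'', and applies the method of non-commutative moments to the random Young diagrams attached to them. We deduce a de Finetti theorem with no dependence on the dimension, and we describe the limits in the Thoma simplex of the tuples of partitions with non-zero Kronecker coefficient.
\end{abstract}

Let $\sym_\infty$ be the group of finitely supported permutations of $\N^*=\{1,2,\ldots\}$. If $K$ is a subgroup of a countable group $G$, we write $\pos(G,K)$ for the compact convex set of positive definite, $K$-biinvariant functions $\varphi$ on $G$ with $\varphi(1)=1$. Its extreme points are the \textbf{spherical functions} of the pair. They are the matrix coefficients of the $K$-fixed unit vectors in the irreducible unitary representations of $G$. When $G=\sym_\infty\times\sym_\infty$ and $K$ is the diagonal, they were found by Thoma \cite{Tho64}. They are the functions $\chi^\omega(\sigma\tau^{-1})$, where $\omega=(\alpha,\beta)$ is a pair of non-increasing non-negative sequences with $\gamma=1-\sum_i(\alpha_i+\beta_i)\geq0$, and where $\chi^\omega$ is multiplicative over disjoint cycles, with
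$$\chi^\omega(j\text{-cycle})=\sum_i\alpha_i^j+(-1)^{j-1}\sum_i\beta_i^j\qquad(j\geq2).$$

Olshanski \cite{Ols90} and Okounkov \cite{Oko97} built the representation theory of this pair, and of the pair formed by $\sym_{2\infty}$ and the hyperoctahedral group. Neretin then discovered that the theory extends to the \textbf{trisymmetric group} $(\sym_\infty)^3$, whose double cosets are triangulated surfaces \cite{Ner12}, and to a large family of pairs in which $K$ is a product of wreath products \cite{Ner15}. For these pairs he constructed spherical functions from tensor products of graded Hilbert spaces, and the problem of finding all the spherical functions remained open. Apart from the cases above, it has been solved for Young subgroups by Nessonov \cite{Nes12}. To our knowledge, no classification was available for $(\sym_\infty)^k$ with $k\geq3$, nor for $(\sym_{3\infty},\sym_3\wr\sym_\infty)$.

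We solve the problem for all these pairs (Theorems \ref{main} and \ref{wreath}). For $(\sym_\infty)^k$, the answer is as follows. One needs a $\Z/2$-graded Hilbert space $V_B$ for \emph{each non-empty subset} $B$ of $\{1,\ldots,k\}$, and the spherical functions are labelled by the even unit vectors
$$\xi\in\bigoplus_{c\text{ set partition of }\{1,\ldots,k\}}\ \ \bigotimes_{B\in c}V_B,$$
up to even isometries of the spaces $V_B$. The tensor product construction corresponds to the partition into singletons. When $k=2$, the only other partition accounts for the parameter $\gamma$.
\bigskip

Our guide is the method of non-commutative moments of Kerov and Olshanski \cite{KO94,IO02}, in the form used by M\'eliot in \cite[\S3--4]{Mel11}. There, the expectation of a sum of cycles is read from the character, the terms with overlapping supports are of lower order, and one obtains the moments of a random measure $X_\lambda$ that records the long rows and columns of a random partition. The mass of the limiting measure at $0$ is the proportion of boxes that lie in no long row or column. For $k=2$ this lost mass is described by the single number $\gamma$. For $k\geq3$ it carries a structure that the $k$ partitions do not see. We show that the permuted points can be regrouped canonically into molecules, in such a way that the same moment computation, applied to permutations of molecules, loses no mass. This gives the compactness needed to reconstruct $\xi$.

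Several other tools are borrowed. Weak limits of transpositions come from \cite{Ols90,Oko97}, approximation by finite groups from \cite{KV81}, graded tensor powers from \cite{Was81,BR87}, and species from \cite{Joy81}. The reconstruction theorems of Doplicher and Roberts \cite{DR89} and of Szegedy \cite{Sze07} are close in spirit, but they concern objects of finite dimension, so that the lost mass does not arise. The shape of our answer recalls the decomposition of a gaussian polynomial into almost gaussian pieces \cite{DS14}.
\bigskip

Section \ref{secspecies} defines the parameters and states the classification. Section \ref{secmol} constructs the molecules, and Section \ref{secmom} contains the moment computation. The proof is completed in Section \ref{secproof}, without assuming Thoma's theorem. Section \ref{secappl} deals with wreath products, the de Finetti theorem and Kronecker coefficients.

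\section{Spherical functions and species of Hilbert spaces}\label{secspecies}

We first introduce one family of pairs to which all the others will be reduced. Hilbert spaces are complex and separable, and scalar products are linear in the first variable.

\subsection{Legs and sites}
A \textbf{coloured set} is a set with a map to a fixed set of colours. All bijections and injections between coloured sets are required to preserve colours. We denote by $\Aut(L)$ the group of bijections of $L$, and by $\setpart(L)$ the set of its set partitions.

Fix a finite non-empty coloured set $I$. The elements of $I\times\N^*$ are called \textbf{legs}, the leg $(i,y)$ having the colour of $i$. The set $I\times\{y\}$ is the \textbf{site} $y$. We put
$$I_n=I\times\{1,\ldots,n\},\qquad G_n=\Aut(I_n),\qquad G=\bigcup_nG_n,$$
and we denote by $K\simeq\sym_\infty$ the subgroup of the maps $(i,y)\mapsto(i,\sigma(y))$. If $I$ has $k$ elements of distinct colours, then $G=(\sym_\infty)^k$ and $K$ is the diagonal. A function $\varphi\in\pos(G,K)$ is \textbf{multiplicative} if $\varphi(gh)=\varphi(g)\varphi(h)$ whenever no site contains both a leg moved by $g$ and a leg moved by $h$.

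\subsection{The free supercommutative algebra on a species}\label{free}
A \textbf{species} $V$ assigns functorially a $\Z/2$-graded Hilbert space $V[B]$ to each finite non-empty coloured set $B$, and an even unitary map to each bijection. We set
$$W[L]=W_V[L]=\bigoplus_{c\in\setpart(L)}\ \bigotimes_{B\in c}V[B],\qquad W[\emptyset]=\C.$$
The different orderings of a tensor product are identified by the sign rule $x\otimes x'=(-1)^{|x||x'|}x'\otimes x$. The parity operator is denoted by $\eps$. The group $\Aut(L)$ acts unitarily on $W[L]$, and concatenation gives an isometric, associative and supercommutative product
$$W[L]\otimes W[L']\hookrightarrow W[L\sqcup L'].$$
Its image is the sum of the components for which $L$ is a union of blocks.

A \textbf{datum} is a pair $(V,\xi)$, where $\xi$ is an even unit vector of $W[I]$. Let $\xi_y$ be the copy of $\xi$ on the site $y$, and let $\xi^n=\xi_1\cdots\xi_n\in W[I_n]$. We define
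$$\varphi_\xi(g)=\scal{g\,\xi^n}{\xi^n}\qquad(g\in G_n).$$
As the product is isometric, this does not depend on $n$ and is multiplicative. The even vectors $\xi_y$ commute, so $\varphi_\xi\in\pos(G,K)$. Concretely, $\varphi_\xi(g)$ is a finite sum of tensor contractions, one for each $c\in\setpart(I_n)$ such that $c$ and $gc$ both refine the partition into sites.

For $J\subset I$, project $\xi$ on $W[J]\otimes W[I\setminus J]$, and let $\rho^J$ be the reduced density operator of this projection on $W[J]$. It is even and non-negative, with trace at most $1$. For an injection $f:L\to I$, let $\rho_f$ be the operator $\rho^{f(L)}$ transported to $W[L]$. Finally, let $\rho_L$ be the compression of $\sum_{f:L\to I}\rho_f$ to the summand $V[L]$. The supports of the operators $\rho_L$ form the smallest subspecies $V'$ such that $\xi\in W_{V'}[I]$. The datum is \textbf{minimal} if $V'=V$. One can always make it so without changing $\varphi_\xi$.

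\subsection{The classification}
\begin{theorem}\label{main}
Let $I$ be any finite non-empty coloured set.
\begin{enumerate}
\item For $\varphi\in\pos(G,K)$, the following are equivalent: $\varphi$ is spherical; $\varphi$ is multiplicative; $\varphi=\varphi_\xi$ for some datum $(V,\xi)$.
\item Each element of $\pos(G,K)$ is the barycentre of a unique probability measure on the compact set of spherical functions.
\item Two minimal data $(V,\xi)$ and $(V',\xi')$ give the same function if and only if there is an even unitary isomorphism of species $V\to V'$ that sends $\xi$ to $\xi'$.
\end{enumerate}
\end{theorem}

\begin{example}
Let $I=\{1,2\}$, with distinct colours. Then $W[I]=(V_1\otimes V_2)\oplus V_{12}$. The squared singular values of the first component of $\xi$ are the $\alpha_i$ in the even-even part, and the $\beta_i$ in the odd-odd part. The squared norm of the second component is $\gamma$. This is Thoma's theorem.
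\end{example}

\begin{example}
For the trisymmetric group,
$$W[I]=(V_1\otimes V_2\otimes V_3)\oplus(V_1\otimes V_{23})\oplus(V_2\otimes V_{13})\oplus(V_3\otimes V_{12})\oplus V_{123}.$$
The spaces $V_{ij}$ and $V_{123}$ appear only once and can be traced out. A spherical function is therefore given by an even tensor $\eta\in V_1\otimes V_2\otimes V_3$, three even non-negative operators $r_i$ on the $V_i$, and a number $\gamma\geq0$, with
$$\|\eta\|^2+\tr r_1+\tr r_2+\tr r_3+\gamma=1.$$
The operator $r_i$ need not commute with the reduced density operator of $\eta$ on $V_i$. For $k\geq4$, a space such as $V_{12}$ appears in several summands and can no longer be eliminated.
\end{example}

\section{Limits of transpositions and molecules}\label{secmol}

The purpose of this section is to recover the set partitions of \S\ref{free} from an abstract representation. Let $K_n\subset K$ be the subgroup that fixes the sites $1,\ldots,n$. We consider a unitary representation $H$ of $G$ in which the subspaces $H_n$ of $K_n$-fixed vectors have a dense union. This holds when $H$ has a cyclic $K$-fixed vector $v$, since $G_nv\subset H_n$.

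\subsection{The operators $A_f$}
We shall constantly use the following principle.
\begin{itemize}
\item[(E)] Let $w,w'\in H_n$. Let $T(y_1,\ldots,y_r)$ be operators indexed by distinct sites $y_i>n$, such that conjugation by $\sigma\in K_n$ replaces each $y_i$ by $\sigma(y_i)$. Then $\scal{T(y_1,\ldots,y_r)w}{w'}$ does not depend on the $y_i$. It can thus be computed by sending any one of them to infinity.
\end{itemize}
A \textbf{chart} on a finite non-empty set of legs $L$ is an injection $f:L\to I$. For a site $y$ that does not meet $L$, let $\tau_{f,y}\in G$ be the involution that exchanges $l$ and $(f(l),y)$ for all $l\in L$. By (E), the weak limit
$$A_f=\lim_{y\to\infty}\tau_{f,y}$$
exists. It is a self-adjoint contraction, and $gA_fg^{-1}=A_{f\circ g^{-1}}$ for $g\in G$.

Let $\vn(L)$ be the von Neumann algebra generated by the $A_f$, where $f$ runs over the charts on subsets of $L$. It commutes with every $g$ that fixes $L$ pointwise, and hence with $\vn(L')$ if $L\cap L'=\emptyset$. Conjugation by $g$ maps $\vn(L)$ onto $\vn(gL)$, in a way that depends only on $g_{|L}$.

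\subsection{An identity with three-cycles}
The two statements below come from a single computation, in which the order of several limits is exchanged.

\begin{lemma}\label{vanish}
Let $L$ be a finite non-empty set of legs, and let $z\in\vn(L)$.
\begin{enumerate}
\item Let $f$ be a chart on $L$ and $f'$ a chart on $L'$, with $M=L\cap L'\neq\emptyset$. If $A_{f'|M}\,z=0$, then $A_{f'}\,z\,A_f=0$.
\item If $z$ is an orthogonal projection and $\sum_fzA_fz=0$, the sum being over all the charts on $L$, then $zA_f=0$ for each of these charts.
\end{enumerate}
\end{lemma}

\begin{proof}
Take charts $f,f'$ on $L,L'$ with $M=L\cap L'\neq\emptyset$. Choose $n$ such that $L\cup L'\subset I_n$, a vector $w\in H_n$, and distinct sites $a,b,y>n$. Put $z_y=\tau_{f,y}\,z\,\tau_{f,y}$, which belongs to $\vn(I\times\{y\})$. We use the involutions
\begin{align*}
r_a&:\ l\leftrightarrow(f'(l),a)&&(l\in L'\setminus L),\\
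s_{a,y}&:\ (f'(l),a)\leftrightarrow(f(l),y)&&(l\in M),\\
t&:\ (f'(l),a)\leftrightarrow(f'(l),b)&&(l\in M).
\end{align*}
With $f''=f'\circ\tau_{f,y}$, one has $A_{f'}z\tau_{f,y}=\tau_{f,y}A_{f''}z_y$ and $\tau_{f'',a}=r_as_{a,y}$. Applying (E) to $a$ and $b$, we get
$$\|A_{f'}z\tau_{f,y}w\|^2=\scal{r_as_{a,y}z_yw}{r_bs_{b,y}z_yw}.$$
The elements $s_{a,y}$, $s_{b,y}$ and $t$ are the three transpositions of three disjoint copies of $M$, so $s_{b,y}s_{a,y}=t\,s_{b,y}$. The elements $r_a$ and $r_b$ commute with these transpositions and with $z_y$, and $t$ commutes with $z_y$. Therefore,
\begin{equation}\label{three}
\|A_{f'}z\tau_{f,y}w\|^2=\scal{T_yw}{w'},\qquad T_y=z_y^*\,s_{b,y}\,z_y,\quad w'=t\,r_ar_bw.
\end{equation}
This number does not depend on $y$, and the vector $w'$ depends neither on $y$ nor on $f$.

(1) Let $y'>n$ be a fourth site, and let $t'$ exchange $(f(l),y)$ and $(f(l),y')$ for $l\in M$. Since $s_{b,y'}s_{b,y}=t's_{b,y'}$,
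$$\scal{T_yw}{T_{y'}w}=\scal{z_y^*z_{y'}^*\,t'\,s_{b,y'}z_{y'}\,z_yw}{w}.$$
By (E), we may send $b$ to infinity. Now $s_{b,y'}z_{y'}=\tau_{f,y'}\,\tau_{f'|M,b}\,z\,\tau_{f,y'}$ tends weakly to $0$, because $A_{f'|M}z=0$. So, for fixed $b$, the bounded vectors $T_yw$ are pairwise orthogonal, and they tend weakly to $0$ as $y\to\infty$. Hence \eqref{three} vanishes, and $A_{f'}z\tau_{f,y}w=0$. It remains to let $y\to\infty$.

(2) Take $L'=L$, and put $\tilde z=\tau_{f',b}\,z\,\tau_{f',b}$. The involution $s_{b,y}$ exchanges by conjugation the commuting projections $z_y$ and $\tilde z$. Hence
$$T_y=\tilde z\,s_{b,y}\,\tilde z=\tau_{f',b}\,(z\,\tau_{f,y}\,z)\,\tau_{f',b},$$
which tends weakly to $\tau_{f',b}(zA_fz)\tau_{f',b}$ as $y\to\infty$. Summing \eqref{three} over $f$ gives $\sum_f\|A_{f'}z\tau_{f,y}w\|^2=0$. Thus $A_{f'}zA_f=0$ for all $f,f'$. The case $f'=f$ reads $(zA_f)^*(zA_f)=0$.
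\end{proof}

\subsection{The molecules of a representation}
For a finite non-empty set of legs $L$, we define three elements of $\vn(L)$:
\begin{itemize}
\item $Z_L$ is the projection on the common kernel of the $A_e$, where $e$ runs over the charts on the non-empty \emph{proper} subsets of $L$;
\item $N_L\leq Z_L$ is the projection on the closed span of the ranges of the $Z_LA_f$, where $f$ runs over the charts on $L$;
\item $D_L=|\Aut(L)|^{-1}\sum_fN_LA_fN_L$, with the sum over the same charts.
\end{itemize}
We interpret $N_L$ as the event that $L$ is a \textbf{molecule}. It vanishes if $L$ has no chart, and $gN_Lg^{-1}=N_{gL}$. If $\emptyset\neq B\subsetneq L$ and $e$ is a chart on $B$, then $Z_LZ_BA_e=Z_LA_e=0$, so
\begin{equation}\label{ZN}
Z_LN_B=0.
\end{equation}
For $c\in\setpart(L)$ we write $N_c=\prod_{B\in c}N_B$, and we set $F_L=\sum_{c\in\setpart(L)}N_c$.

\begin{proposition}\label{molecules}
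These operators have the following properties.
\begin{enumerate}
\item If $L\neq L'$ and $L\cap L'\neq\emptyset$, then $N_LN_{L'}=0$. Consequently, all the $N_L$ commute, and the $N_c$ with $c\in\setpart(L)$ are mutually orthogonal projections.
\item For every chart $f$ on $L$, one has $F_LA_f=A_f$.
\item The operator $D_L$ is injective on the range of $N_L$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Lemma \ref{vanish}(1) with $z=Z_L$ shows that
\begin{equation}\label{AN}
A_{f'}N_L=0\quad\text{if the domain of $f'$ meets $L$ in a non-empty proper subset of $L$.}
\end{equation}
By symmetry, we may assume that $L\not\subset L'$. Each generator of $\vn(L')$ then either comes from a set disjoint from $L$, or satisfies \eqref{AN}. In both cases it commutes with $N_L$. So $Z_{L'}$ commutes with $N_L$, and $N_LZ_{L'}A_{f'}=Z_{L'}N_LA_{f'}=0$ for every chart $f'$ on $L'$.

(2) We argue by induction on $|L|$. For a singleton, $Z_L=1$ and the claim follows from the definition of $N_L$. In general, put $F'=F_L-N_L$. Let $e$ be a chart on a non-empty proper subset $M$ of $L$, and let $R=L\setminus M$. By \eqref{AN}, $A_eN_c=0$ when a block of $c$ meets both $M$ and $R$. With the induction hypothesis, this gives $A_eF'=A_eF_MF_R=A_eF_R$.

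Set $z=A_e(1-F')=(1-F_R)A_e$ and $Y=zA_f$. By induction, $A_{f|R}\,z=0$. The domain of the chart $f\circ\tau_{e,y}$ meets $L$ in $R$, where this chart agrees with $f$. Lemma \ref{vanish}(1) thus gives
$$A_f\,\tau_{e,y}\,Y=\tau_{e,y}\,A_{f\circ\tau_{e,y}}\,z\,A_f=0.$$
Letting $y\to\infty$, we obtain $Y^*Y=A_fA_eY=0$. So $A_e(1-F')A_f=0$ for all $e$, which means that $(1-F')A_f$ takes its values in the range of $Z_L$. Since $Z_LF'=0$ by \eqref{ZN},
$$(1-F')A_f=Z_L(1-F')A_f=Z_LA_f=N_LA_f.$$

(3) Let $z\in\vn(L)$ be the projection on the intersection of $\ker D_L$ with the range of $N_L$. Then $\sum_fzA_fz=0$, so $zZ_LA_f=zA_f=0$ for all $f$ by Lemma \ref{vanish}(2). Hence $z=zN_L=0$.
\end{proof}

Suppose now that $v$ is a $K$-fixed vector. If $f:I\times\{x\}\to I$ is the natural chart, then $\tau_{f,y}\in K$. So $A_fv=v$, and $F_{I\times\{x\}}v=v$. Taking the product over $x\leq n$, we get
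\begin{equation}\label{cover}
v=\sum_cN_cv,\quad\text{where $c\in\setpart(I_n)$ refines the partition into sites.}
\end{equation}
By orthogonality, $N_cv=0$ for every other $c\in\setpart(I_n)$.

\section{Observables of diagrams and random multipartitions}\label{secmom}

In this section, $\varphi\in\pos(G,K)$ is arbitrary, and $(H,v)$ is the cyclic representation such that $\varphi(g)=\scal{gv}{v}$. We attach a random partition to each type of molecule, and we prove that almost all its boxes lie in a bounded number of rows and columns.

\subsection{Frobenius moments}
For a partition $\lambda$, the modified Frobenius coordinates are $a_i=\lambda_i-i+\frac12$ and $b_i=\lambda_i'-i+\frac12$, where $i$ runs over the diagonal boxes. They are set to $0$ for larger $i$, and their total sum is $|\lambda|$. Put
$$p_j(\lambda)=\sum_ia_i^j+(-1)^{j-1}\sum_ib_i^j,$$
so that $|p_j(\lambda)|\leq|\lambda|^j$. The sum of the cycles $(i_1,\ldots,i_j)$ over all $j$-tuples of distinct elements of $\{1,\ldots,|\lambda|\}$ is central in the group algebra. It acts on the irreducible module $[\lambda]$ by a scalar $\varSigma_j(\lambda)$. We need the following known result.

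\begin{theorem}[\cite{KO94}, {\cite[Proposition 3.4]{IO02}}]\label{KO}
The function $\varSigma_j-p_j$ is a polynomial in the $p_i$ of degree at most $j-1$, for the grading $\deg p_i=i$.
\end{theorem}

\subsection{A universal species}\label{universal}
Let $\types$ be a set of representatives of the isomorphism classes of non-empty subsets of $I$. A \textbf{frame} of a coloured set $L$ is a bijection $B\to L$ with $B\in\types$, and $L$ is then said to be of type $B$. Let $E$ be the graded Hilbert space with orthonormal basis $(x_j)_{j\in\Z\setminus\{0\}}$, where $x_j$ is even for $j>0$ and odd for $j<0$. The \textbf{universal species} is
$$V[L]=\ell^2(\text{frames of }L)\otimes E.$$
Until the end of \S\ref{existence}, the letter $W$ refers to this species. Up to signs, $W[L]$ has a natural orthonormal basis. It is indexed by the set partitions of $L$ in which each block carries a frame and a label $j\in\Z\setminus\{0\}$.

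\begin{proposition}\label{realization}
For each $n$, there are random partitions $(\lambda_B)_{B\in\types}$ and a random unit vector $\Psi\in W[I]^{\otimes n}\subset W[I_n]$, taking finitely many values, such that:
\begin{enumerate}
\item $\Psi$ is fixed by the permutations of the $n$ sites, and $\varphi(g)=\esper[\scal{g\Psi}{\Psi}]$ for $g\in G_n$.
\item Each basis vector that occurs in $\Psi$ has exactly $a_i(\lambda_B)+b_i(\lambda_B)$ blocks of type $B$ with label $\pm i$.
\item For all $B\in\types$ and $j\geq1$,
$$\lim_{n\to\infty}\frac{\esper[\varSigma_j(\lambda_B)]}{n^j}=\sum_{\substack{L\subset I\times\{1\}\\L\text{ of type }B}}\scal{D_L^{j-1}N_Lv}{v}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H'$ be the finite-dimensional $G_n$-module spanned by the vectors $gN_cv=N_{gc}\,gv$, with $g\in G_n$ and $c\in\setpart(I_n)$. It contains $v$ by \eqref{cover}, and $H'=\bigoplus_cN_cH'$. A framed partition $\hat c$ is a set partition $c$ of $I_n$ with a frame on each block. If $N_c\neq0$, there are $\mathrm{fr}(c)=\prod_{L\in c}|\Aut(L)|$ framed partitions over $c$. We set
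$$\widehat H=\bigoplus_{\hat c}N_cH',\qquad\hat v=\bigoplus_{\hat c}\frac{N_cv}{\sqrt{\mathrm{fr}(c)}}.$$
An element $g\in G_n$ acts by sending the fibre over $\hat c$ to the fibre over $g\hat c$, and $\scal{g\hat v}{\hat v}=\varphi(g)$.

If $\hat c$ has $m_B$ blocks of type $B$, its stabilizer is $\prod_B\sym_{m_B}$, which permutes the blocks compatibly with their frames. Choose one $\hat c$ in each orbit, split its fibre orthogonally into irreducible modules $\bigotimes_B[\lambda_B]$, and transport this splitting by $G_n$. This writes $\widehat H$ as an orthogonal sum of induced modules $\widehat H_\kappa$. Each of them is graded by framed partitions and comes with a family $(\lambda_B)$.

The space $W[I_n]$ is also graded by framed partitions, with fibres $\bigotimes_BE^{\otimes m_B}$. For a partition $\lambda$ of $m$, consider the subspace of $E^{\otimes m}$ in which $x_i$ occurs $\lambda_i-i+1$ times and $x_{-i}$ occurs $\lambda_i'-i$ times, for each diagonal box $i$. It is induced from a Young subgroup, with trivial characters for the $x_i$ and sign characters for the $x_{-i}$. It contains $[\lambda]$ by Pieri's rules, since $\lambda$ is built by adding its first row, the rest of its first column, the rest of its second row, and so on. Inducing these embeddings, we obtain isometries $\widehat H_\kappa\to W[I_n]$ that commute with $G_n$ and respect the gradings.

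Let $\hat v_\kappa$ be the component of $\hat v$ in $\widehat H_\kappa$. Choose $\kappa$ with probability $\|\hat v_\kappa\|^2$, and let $\Psi$ be the image of $\hat v_\kappa/\|\hat v_\kappa\|$. By \eqref{cover}, $\Psi$ only involves set partitions that refine the sites, so $\Psi\in W[I]^{\otimes n}$. Properties (1) and (2) hold by construction.

Let us prove (3). On each fibre of $\widehat H_\kappa$, the sum of the cyclic permutations of $j$ distinct framed blocks of type $B$ acts by $\varSigma_j(\lambda_B)$. We pair with $\hat v$, and we sum first over the other blocks and their frames. This gives
$$\esper[\varSigma_j(\lambda_B)]=\frac1{|\Aut(B)|^j}\sum_{(L_1,\ldots,L_j)}\scal{C(L_1,\ldots,L_j)\,N_{L_1}\cdots N_{L_j}v}{v}.$$
Here the $L_r$ are disjoint framed sets of type $B$, each contained in one of the first $n$ sites, and $C$ is the corresponding cyclic permutation. The terms where two sets share a site contribute $O(n^{j-1})$.

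The other terms do not depend on the $j$ sites, which can be chosen in $n^j+O(n^{j-1})$ ways. So we may place $L=L_1$ in the first site. The frame of $L$ being fixed, a framed set $L_r$ in the site $y_r$ amounts to a chart $f_r$ on $L$, and $C=\tau_j\cdots\tau_2$ with $\tau_r=\tau_{f_r,y_r}$. One has $N_L\tau_rN_L=\tau_rN_{L_r}N_L$. Moreover, $N_{L_r}$ commutes with $\tau_{r'}$ for $2\leq r\neq r'$, and $N_{L_1}\cdots N_{L_j}$ commutes with every $\tau_r$. It follows that
$$C\,N_{L_1}\cdots N_{L_j}=(N_L\tau_jN_L)\cdots(N_L\tau_2N_L)\,N_L.$$
By (E), each $\tau_r$ can be replaced by $A_{f_r}$. Each sum over $f_r$, divided by $|\Aut(B)|$, then produces a factor $D_L$. The last factor $|\Aut(B)|^{-1}$ cancels the choice of the frame of $L$.
\end{proof}

\subsection{The random measures lose no mass}
As in \cite[\S4.2]{Mel11}, we encode a partition by the measure
$$X_\lambda=\sum_i\frac{a_i}n\,\delta_{a_i/n}+\sum_i\frac{b_i}n\,\delta_{-b_i/n},\qquad\int x^{j-1}\,X_\lambda(dx)=\frac{p_j(\lambda)}{n^j}.$$

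\begin{proposition}\label{tight}
For every $B\in\types$,
$$\lim_{d\to\infty}\ \limsup_{n\to\infty}\ \frac1n\,\esper\Big[\sum_{i>d}\big(a_i(\lambda_B)+b_i(\lambda_B)\big)\Big]=0.$$
\end{proposition}

\begin{proof}
Let $\mu_B$ be the sum, over the sets $L\subset I\times\{1\}$ of type $B$, of the spectral measures of $D_L$ at the vectors $N_Lv$. It has compact support, and $\mu_B(\{0\})=0$ by Proposition \ref{molecules}(3).

Since $|\lambda_B|\leq|I|\,n$, the measures $\esper[X_{\lambda_B}]$ are supported by $[-|I|,|I|]$. By Theorem \ref{KO} and Proposition \ref{realization}(3), their moments converge to those of $\mu_B$. They therefore converge weakly to $\mu_B$. For $i>d$, both $a_i/n$ and $b_i/n$ are at most $|I|/d$. The upper limit in the statement is thus at most $\mu_B([-|I|/d,|I|/d])$, which tends to $\mu_B(\{0\})=0$.
\end{proof}

\section{Proof of the classification}\label{secproof}

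\subsection{Existence of the parameter}\label{existence}
We pass to the limit by means of the bosonic de Finetti theorem.

\begin{theorem}[\cite{Sto69,HM76}]\label{HM}
Let $\mathfrak h$ be a separable Hilbert space. For $r\geq1$, let $\Delta^{(r)}$ be a non-negative operator of trace $1$ on $\mathfrak h^{\otimes r}$, supported by the symmetric tensors and equal to the partial trace of $\Delta^{(r+1)}$ over the last factor. Then there is a Borel probability measure $\nu$ on the unit sphere of $\mathfrak h$ such that $\Delta^{(r)}=\int|\xi^{\otimes r}\rangle\langle\xi^{\otimes r}|\,\nu(d\xi)$ for all $r$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, parts (1) and (2)]
Let $\varphi\in\pos(G,K)$, and let $\Delta_n=\esper[\,|\Psi\rangle\langle\Psi|\,]$, with $\Psi$ as in Proposition \ref{realization}. Let $\Delta_n^{(r)}$ be the partial trace of $\Delta_n$ over the last $n-r$ factors of $W[I]^{\otimes n}$. Let $Q_d$ be the finite rank projection of $W[I]$ on the span of the \emph{even} basis vectors whose labels all lie in $[-d,d]$.

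The diagonal of $\Delta_n$ is the law of an exchangeable word of length $n$, whose letters are basis vectors of $W[I]$. An odd letter is never repeated in this word. Indeed, the transposition of two of its occurrences would act by $-1$ on the corresponding basis tensor, whereas it fixes $\Psi$. So the number of odd letters with labels in $[-d,d]$ is bounded in terms of $d$ and $I$. The number of letters with a label outside $[-d,d]$ is controlled by Propositions \ref{realization}(2) and \ref{tight}. By exchangeability and a union bound,
$$\lim_{d\to\infty}\ \limsup_{n\to\infty}\ \tr\big(\Delta_n^{(r)}(1-Q_d^{\otimes r})\big)=0\qquad\text{for all }r.$$
For a density operator $\Delta$ and a projection $Q$, one has $\|\Delta-Q\Delta Q\|_1\leq2\sqrt{\tr\Delta(1-Q)}$. A diagonal extraction thus gives a subsequence along which every $\Delta_n^{(r)}$ converges in trace norm. The limits are supported by the tensor powers of the even part $\mathfrak h$ of $W[I]$, on which the permutations of sites act without signs. So Theorem \ref{HM} applies to them.

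For $g\in G_r$, let $\bar g$ be the compression to $W[I]^{\otimes r}$ of the action of $g$ on $W[I_r]$. Then $\varphi(g)=\tr(\Delta_n^{(r)}\bar g)$ for all $n\geq r$, and in the limit
\begin{equation}\label{integral}
\varphi(g)=\int\varphi_\xi(g)\,\nu(d\xi)\qquad(g\in G).
\end{equation}

If $\varphi$ is extreme, then $\varphi_\xi=\varphi$ for almost every $\xi$, for otherwise one could split $\nu$ and decompose $\varphi$. We already know that each $\varphi_\xi$ is multiplicative. Suppose finally that $\varphi$ is multiplicative. Given $g$, let $g'$ be a $K$-conjugate of $g^{-1}$ supported on other sites. For any measure $\nu$ satisfying \eqref{integral},
\begin{equation}\label{variance}
\int|\varphi_\xi(g)|^2\,\nu(d\xi)=\varphi(gg')=|\varphi(g)|^2.
\end{equation}
So $\varphi_\xi(g)$ has variance $0$, and $\varphi_\xi=\varphi$ almost surely. If $\varphi$ is a convex combination of two elements of $\pos(G,K)$, we apply this to the same combination of their measures, and we find that $\varphi$ is extreme. This proves (1).

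The multiplicative functions form a closed subset of $\pos(G,K)$. On this subset, the evaluations $\varphi\mapsto\varphi(g)$ span a unital self-adjoint algebra that separates points. Part (2) follows from \eqref{integral} and the Stone--Weierstrass theorem.
\end{proof}

\subsection{Uniqueness of the parameter}
Let $(V,\xi)$ be any datum. We denote by $H_\xi$ the completed union of the spaces $W[I_n]$ for the embeddings $w\mapsto w\,\xi_{n+1}$, and by $v$ the common image of the vectors $\xi^n$. Section \ref{secmol} applies to $H_\xi$, and its operators can be computed.

\begin{lemma}\label{model}
Let $L\subset I_n$. For a chart $f$ on $L$, the operator $A_f$ acts by $\eps\rho_f\otimes1$ on $W[L]\otimes W[I_n\setminus L]$, and by $0$ on the orthogonal complement of this space in $W[I_n]$. If the datum is minimal, then $N_L$ is the projection on the components having $L$ as a block, and on these components $D_L$ acts by $|\Aut(L)|^{-1}\eps\rho_L$ on the factor $V[L]$.
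\end{lemma}

\begin{proof}
Put $J=f(L)$, and let $y>n$. We apply $\tau_{f,y}$ to $w\,\xi_y$ and project on $W[I_n]\,\xi_y$. A block of $w$ that meets both $L$ and its complement becomes a block that meets both $I_n$ and the site $y$, so it contributes $0$. The same holds for a block of $\xi$ that meets both $J$ and $I\setminus J$.

The remaining part of $\xi$ has a Schmidt decomposition $\sum_i\sqrt{q_i}\,u_iu_i'$, where $u_i\in W[J]$ and $u_i'\in W[I\setminus J]$ are homogeneous of the same parity. Take $w=xx'$ with $x\in W[L]$ homogeneous, and identify $W[L]$ with $W[J]$ by $f$. The involution exchanges $x$ and $u_i$ with the sign $(-1)^{|x||u_i|}$. The projection then gives $\sum_i(-1)^{|u_i|}q_i\scal{x}{u_i}\,u_ix'$, which is the first claim.

Let $N_L^0$ be the projection on the components having $L$ as a block. The first claim shows that $N_L^0\leq Z_L$, and that $A_f$ takes its values in the components where $L$ is a union of blocks. Suppose by induction that $N_B=N_B^0$ for $\emptyset\neq B\subsetneq L$. Then \eqref{ZN} gives $Z_LA_f=N_L^0A_f$. In the factor $V[L]$, the closed span of the ranges of these operators is the support of $\rho_L$, which is all of $V[L]$ by minimality. So $N_L=N_L^0$, and the formula for $D_L$ follows.
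\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (3)]
Isomorphic data clearly give the same function. Conversely, let $(V,\xi)$ be minimal. For $s\neq0$, let $P_{L,s}$ be the spectral projection of $D_L$ at $s$. Since $\rho_L$ is injective and of trace class, Lemma \ref{model} gives a decomposition of species $V=\bigoplus_{s\neq0}V_s$. Each $V_s[L]$ is finite-dimensional, even if $s>0$ and odd if $s<0$.

The $P_{L,s}$ are built canonically inside the von Neumann algebra generated by $G$. Their restrictions to the cyclic subspace of $v$ are therefore determined by $\varphi_\xi$. So are all the numbers
\begin{equation}\label{invariants}
\scal{g\,P_{L_1,s_1}\cdots P_{L_r,s_r}v}{v}.
\end{equation}
Identify $I$ with the first site. For $B\in\types$ and $h\in\Aut(B)$,
$$\sum_{f:B\to I}\scal{(fhf^{-1})\,P_{f(B),s}v}{v}=|s|\,|\Aut(B)|\,\tr\big(h\,|\,V_s[B]\big).$$
Hence $\varphi_\xi$ determines each $\Aut(B)$-module $V_s[B]$. If $\varphi_\xi=\varphi_{\xi'}$, we may thus assume that $V'=V$, with the same decomposition.

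Let $U_{B,s}$ be the group of unitaries of $V_s[B]$ that commute with $\Aut(B)$. The compact group $U=\prod_{B,s}U_{B,s}$ acts on $V$ by even automorphisms. Fix a finite set $S$ of eigenvalues, let $W_S$ be the algebra built on $\bigoplus_{s\in S}V_s$, and let $\xi_S,\xi_S'$ be the projections of $\xi,\xi'$ on $W_S[I]$. The finite-dimensional space $W_S[I_n]$ is the sum of the $U$-stable subspaces
$$Y_c=\bigotimes_{L\in c}V_{s(L)}[L],$$
where $c$ runs over the set partitions of $I_n$ with blocks labelled by $S$. The projection on $Y_c$ is $P_c=\prod_{L\in c}P_{L,s(L)}$.

We claim that the operators $gP_c$, with $g\in G_n$, span the commutant of $U$ on $W_S[I_n]$. The scalars of $U_{B,s}$ detect the number $m_{B,s}$ of blocks of type $B$ and label $s$. So a non-zero intertwiner $Y_c\to Y_{c'}$ can exist only if $c'\in G_nc$, and it suffices to treat $c'=c$. The stabilizer of $c$ is $\prod_{B,s}\Aut(B)\wr\sym_{m_{B,s}}$. Its commutant on $Y_c$ is the tensor product of the symmetric powers of order $m_{B,s}$ of the algebras $\mathrm{End}_{\Aut(B)}(V_s[B])$. These powers are spanned by the tensor powers of unitary elements, so this commutant is spanned by $U$. The claim follows from the double commutant theorem.

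By the claim and \eqref{invariants}, the vectors $(\xi_S)^n$ and $(\xi'_S)^n$ give the same expectation to each operator that commutes with $U$. Apply this to $\int_U|(u\xi_S)^n\rangle\langle(u\xi_S)^n|\,du$:
$$\int_U|\scal{\xi_S'}{u\xi_S}|^{2n}\,du=\int_U|\scal{\xi_S}{u\xi_S}|^{2n}\,du.$$
Taking $2n$-th roots and letting $n\to\infty$, we get $\max_u|\scal{\xi'_S}{u\xi_S}|=\|\xi_S\|^2$. Now let $S$ exhaust the eigenvalues. By compactness, $|\scal{\xi'}{u\xi}|=1$ for some $u\in U$. The remaining phase is absorbed by the automorphism that multiplies each $V[B]$ by $\mathrm e^{\mathrm i\theta|B|}$, for a suitable $\theta$.
\end{proof}

\section{Wreath products, tensors and Kronecker coefficients}\label{secappl}

We now pass to larger subgroups, compare our list with the tensor product construction, and draw two consequences for finite symmetric groups.

\subsection{Products of wreath products}
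Write $I=J_1\sqcup\cdots\sqcup J_m$, and choose subgroups $\Gamma_t\subset\Aut(J_t)$. Let
$$K'=\prod_{t=1}^m\Gamma_t\wr\sym_\infty\subset G,$$
where the $t$-th factor permutes the sets $J_t\times\{y\}$ and acts by $\Gamma_t$ inside each of them.

\begin{theorem}\label{wreath}
The spherical functions of $(G,K')$ are the $\varphi_\xi$ with $\xi=\xi^{(1)}\cdots\xi^{(m)}$, where each $\xi^{(t)}\in W[J_t]$ is an even unit vector fixed by $\Gamma_t$.
\end{theorem}

\begin{proof}
Since $K\subset K'$, the set $\pos(G,K')$ is the face of $\pos(G,K)$ defined by $\varphi_{|K'}=1$. Its extreme points are the $\varphi_\xi$ that lie in this face, and the stated vectors clearly qualify. Conversely, by Lemma \ref{model}, the value of $\varphi_\xi$ on the exchange of $J_t\times\{1\}$ and $J_t\times\{2\}$ is $\tr(\eps(\rho^{J_t})^2)$. It equals $1$ only if $\rho^{J_t}$ is the projection on an even unit vector $\xi^{(t)}$. If this holds for all $t$, then $\xi$ is the product of the $\xi^{(t)}$, after adjusting a phase. Finally, $\scal{h\xi^{(t)}}{\xi^{(t)}}=\varphi_\xi(h)=1$ for $h\in\Gamma_t$.
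\end{proof}

\begin{example}
Suppose that there is only one colour. If the $J_t$ are singletons, the parameter is the Gram matrix of $m$ unit vectors, up to their phases. This is Nessonov's classification. If $m=1$, $|I|=2$ and $\Gamma_1=\sym_2$, it consists of a symmetric tensor on the even part of $V_1$, an antisymmetric tensor on the odd part, and a number $\gamma$. This is the hyperoctahedral case of \cite{Ols90,Oko97}. Taking $|I|=k$ and $\Gamma_1=\sym_k$ gives the spherical functions of $(\sym_{k\infty},\sym_k\wr\sym_\infty)$ for all $k$.
\end{example}

\subsection{A de Finetti theorem independent of the dimension}
Call $\varphi_\xi$ a \textbf{tensor function} if $V$ is finite-dimensional and vanishes outside singletons. In this case, $\xi$ is an even tensor with one index for each element of $I$.

\begin{theorem}\label{definetti}
Every spherical function of $(G,K)$ is a pointwise limit of tensor functions. Moreover, for all $r\geq1$ and $\delta>0$, there is an integer $n_0=n_0(I,r,\delta)$ with the following property. If $n\geq n_0$, and if $\Psi$ is a unit vector fixed by $K\cap G_n$ in any unitary representation of $G_n$, then $g\mapsto\scal{g\Psi}{\Psi}$ is within $\delta$ of a convex combination of tensor functions, uniformly on $G_r$.
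\end{theorem}

\begin{proof}
By \S\ref{existence}, we may take for $V$ the universal species. By continuity, we may keep only the labels $j$ with $|j|\leq d$. Mark one element in each $B\in\types$, and fix an integer $M$. To each colour, attach the space with orthonormal basis $t(B,b,j,p)$, where $B\in\types$, $b\in B$ has this colour, $0<|j|\leq d$ and $1\leq p\leq M$. Such a vector is declared odd if $b$ is marked and $j<0$, and even otherwise. These spaces define a species $T$ supported by singletons. For a frame $\iota:B\to L$, set
$$\Theta(\iota\otimes x_j)=\frac1{\sqrt M}\sum_{p=1}^M\ \prod_{b\in B}t(B,b,j,p)_{\iota(b)}\in W_T[L],$$
where the subscript indicates the leg that carries the vector. This extends to an even, multiplicative and equivariant map $\Theta:W\to W_T$.

A basis vector of $W[I_n]$ is sent to a unit vector, which is a sum over the choices of one index $p$ per block. The terms with a repeated index have total norm $O(M^{-1/2})$. Each of the other terms determines the blocks, their frames and their labels. Hence $\Theta^*\Theta\to1$ on $W[I_n]$ as $M\to\infty$. The tensor functions attached to $\Theta\xi/\|\Theta\xi\|$ therefore converge to $\varphi_\xi$.

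If the second assertion failed, a sequence of counterexamples with $n\to\infty$ would have a pointwise limit point in $\pos(G,K)$. By Theorem \ref{main} and the first assertion, this point lies in the closed convex hull of the tensor functions, a contradiction.
\end{proof}

In particular, one can take for $\Psi$ a symmetric state of $n$ particles with values in $\C^{d_1}\otimes\cdots\otimes\C^{d_k}$. The numbers $\scal{g\Psi}{\Psi}$ are then the expectations of the observables that are invariant under local unitaries, and $n_0$ does not depend on the $d_i$. Odd vectors are indispensable here. For $k=2$, the product of two totally antisymmetric states gives the value $-1$ to a transposition in the first factor, whereas ungraded tensors give non-negative values. This is the known obstruction to dimension-free de Finetti theorems, see \cite{CKMR07}.

\subsection{Limits of non-zero Kronecker coefficients}
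Let $G=(\sym_\infty)^k$. For a datum $(V,\xi)$ and $i\leq k$, let $\omega_i(\xi)$ be the point of the Thoma simplex formed by the eigenvalues of $\rho^{\{i\}}$ on the even and odd parts of $V_i$. By (E) and Lemma \ref{model}, the value of $\varphi_\xi$ on a $j$-cycle of the $i$-th factor is $\tr(\eps^{j-1}(\rho^{\{i\}})^j)$ for $j\geq2$. So $\varphi_\xi$ restricts to $\chi^{\omega_i(\xi)}$ on this factor.

For a partition $\lambda$ of $n$, put $\omega(\lambda)=((a_i/n)_i,(b_i/n)_i)$. We use two results of Kerov and Vershik \cite{KV81}, in which $n\to\infty$ and convergence is coordinatewise:
\begin{itemize}
\item if $\omega(\lambda)\to\omega$, the normalized character of $[\lambda]$ converges pointwise to $\chi^\omega$;
\item if $\lambda$ is drawn according to the coefficients of $\chi^\omega_{|\sym_n}$ in the basis of normalized irreducible characters, then $\omega(\lambda)\to\omega$ in probability (see also \cite[\S4]{Mel11}).
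\end{itemize}
We say that partitions $\lambda^1,\ldots,\lambda^k$ of $n$ form a \textbf{Kronecker tuple} if $[\lambda^1]\otimes\cdots\otimes[\lambda^k]$ contains a non-zero $\sym_n$-fixed vector. With a bounded number of rows, the limits of such tuples are the spectra of the marginals of pure states \cite{Kly04,CM06,CHM07}. The next result puts no restriction on the shapes.

\begin{theorem}
A point $(\omega_1,\ldots,\omega_k)$ is a limit of points $(\omega(\lambda^1),\ldots,\omega(\lambda^k))$, for Kronecker tuples of sizes tending to infinity, if and only if there is a datum with $\omega_i(\xi)=\omega_i$ for all $i$.
\end{theorem}

\begin{proof}
Given a convergent sequence of Kronecker tuples, take the matrix coefficients of fixed unit vectors. They have a pointwise limit point $\varphi\in\pos(G,K)$. On the $i$-th factor, each of them is a central matrix coefficient of a multiple of $[\lambda^i]$, hence the normalized character of $[\lambda^i]$. So $\varphi$ restricts to the multiplicative function $\chi^{\omega_i}$. Write $\varphi$ as in \eqref{integral}. The computation \eqref{variance}, with $g$ in the $i$-th factor, shows that $\omega_i(\xi)=\omega_i$ for almost every $\xi$.

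Conversely, given a datum, decompose $\xi^n$ into isotypic components under $(\sym_n)^k$. Each component is fixed by the diagonal, so the non-zero ones are indexed by Kronecker tuples. Their squared norms define a random Kronecker tuple, whose $i$-th entry follows the law attached to $\chi^{\omega_i(\xi)}$. The second result of Kerov and Vershik concludes the proof.
\end{proof}

\section*{Conclusion}
Three facts have been established for the pairs $(G,K)$.
\begin{enumerate}
\item In a representation generated by a $K$-fixed vector, the legs are grouped canonically into molecules. The Young diagrams attached to the molecules lose no mass in the limit.
\item The spherical functions correspond bijectively to the isomorphism classes of minimal data. The classifications of Thoma, Olshanski--Okounkov and Nessonov for spherical functions are special cases.
\item The graded tensor functions are dense among the spherical functions, and the molecules with more than one leg describe how they degenerate.
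\end{enumerate}
Two questions remain open. Our proof of Theorem \ref{definetti} uses compactness and gives no bound on $n_0$; a quantitative form of Lemma \ref{vanish} would be a first step towards one. Also, for $k=2$, Okounkov \cite{Oko97} classified all the irreducible admissible representations, including those with no $K$-fixed vector. Section \ref{secmol} constructs the molecules in that generality, and it may serve as a starting point for the same classification when $k\geq3$.

\end{document}
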